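\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\numberwithin{equation}{section}
\newtheorem*{main}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\ur}{\mathrm{ur}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Br}{Br}

\begin{document}
\title{On Anticyclotomic Selmer Groups over Function Fields}
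\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be a non-isotrivial elliptic curve over a global function field $k$ of characteristic $p$, and let $K/k$ be a separable quadratic extension. We prove that over a general anticyclotomic $\Z_p$-extension of $K$, ramified above an ordinary place, the Selmer group of $E$ has the structure at the trivial character predicted by Mazur and Bertolini--Darmon, and that the sign conjecture of Mazur and Rubin holds. The rank of $E$ is arbitrary. Every other structure which has the same rank over the Iwasawa algebra and respects the dihedral symmetry occurs over some special extension.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

We settle the function field case of the conjecture of Mazur and Bertolini--Darmon on the maximal non-degeneracy of anticyclotomic derived heights, together with the sign conjecture of Mazur and Rubin. In characteristic $p$ there are infinitely many anticyclotomic $\Z_p$-extensions. We show that both conjectures hold for a general one, and that they can fail for special ones. The proof rests on Voloch's description of an ordinary elliptic curve by its Serre--Tate parameter (\cite{vo}), on the local Leopoldt property of function fields (\cite{ki,klt}) and on a theorem of Brauer about $p$-adic forms (\cite{bra}).

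Let $p$ be any prime, and let $E$ be an elliptic curve with non-constant $j$-invariant over a global function field $k$ of characteristic $p$. Fix a separable quadratic extension $K/k$, and an element $\tau$ of the absolute Galois group of $k$ which is non-trivial on $K$. Fix also a place $\fp$ of $k$ where $E$ has good ordinary reduction, and let $S$ be the set of places of $K$ above $\fp$. Put
$$\cS=\Q_p\otimes\varprojlim_n\Sel_{p^n}(E/K).$$
Write $\cS^{\pm}$ for the eigenspaces of $\tau$ and $r^{\pm}$ for their dimensions, and set
$$r=r^++r^-=2s+\varepsilon,\qquad \varepsilon\in\{0,1\}.$$

We call a $\Z_p^d$-extension $L_\infty/K$ \emph{anticyclotomic} if it is unramified outside $S$, it is Galois over $k$, and $\tau$ acts on $\Gamma=\Gal(L_\infty/K)$ by inversion. Such extensions exist for every $d$. Let $\Lambda=\Z_p[[\Gamma]]$, let $I$ be its augmentation ideal, and let $X(L_\infty)$ be the Pontryagin dual of $\Sel_{p^\infty}(E/L_\infty)$. It is a finitely generated $\Lambda$-module (\cite{ta}). The $\Z_p$-extensions of $K$ inside $L_\infty$ correspond to the lines in $\Hom(\Gamma,\Q_p)$, that is, to the points of $\mathbb P^{d-1}(\Q_p)$.

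Now let $K_\infty/K$ be an anticyclotomic $\Z_p$-extension with layers $K_n$. The localization $\Lambda_I$ is a discrete valuation ring. Given positive integers $m_1\le\dots\le m_s$, we say that $K_\infty$ has \emph{type} $(m_1,\dots,m_s)$ if
\begin{equation}\label{e:type}
X(K_\infty)_I\simeq\Lambda_I^{\varepsilon}\oplus\bigoplus_{i=1}^s(\Lambda_I/I^{m_i})^2.
\end{equation}
Let $o$ be the number of odd $m_i$. We call the type \emph{admissible} if
$$o\le\min(r^+,r^-),\qquad\text{and}\quad o\equiv r^+\!\!\pmod 2\quad\text{in case }\varepsilon=0.$$
If $\varepsilon=1$, exactly one of the numbers $r^{\pm}-o$ is odd, and the corresponding sign is the \emph{sign of the type}. The \emph{minimal type} is the one for which (\ref{e:type}) reads
\begin{equation}\label{e:minimal}
X(K_\infty)_I\simeq\Lambda_I^{\varepsilon}\oplus(\Lambda_I/I)^{2\min(r^+,r^-)}\oplus(\Lambda_I/I^2)^{|r^+-r^-|-\varepsilon}.
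\end{equation}
Finally, the space $\cN(K_\infty)\subset\cS$ of \emph{universal norms} is the span of the image of $\varprojlim_nT_p\Sel_{p^\infty}(E/K_n)$, where the limit is taken under corestriction.

With these definitions our result is the following.

\begin{main}
Let $E/k$ be a non-isotrivial elliptic curve, let $K/k$ be a separable quadratic extension, and let $\fp$ be a place of good ordinary reduction.
\begin{enumerate}
\item There is an anticyclotomic $\Z_p$-extension of minimal type. Let $L_\infty$ be any anticyclotomic $\Z_p^d$-extension containing one. Then the $\Z_p$-extensions of minimal type inside $L_\infty$ form a non-empty Zariski open subset of $\mathbb P^{d-1}(\Q_p)$. The module $X(L_\infty)$ has rank $\varepsilon$, and if $\varepsilon=0$ its characteristic ideal vanishes at the trivial character to order exactly $2\max(r^+,r^-)$.
\item A type occurs for some anticyclotomic $\Z_p$-extension if and only if it is admissible.
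\item If $K_\infty$ has type $(m_1,\dots,m_s)$, then $\cN(K_\infty)$ has dimension $\varepsilon$. If $\varepsilon=1$, then $\tau$ acts on it by the sign of the type. In particular, for the minimal type the universal norms lie in the larger of $\cS^+$ and $\cS^-$.
\end{enumerate}
\end{main}

\noindent
{\bf Remarks}:\quad For an elliptic curve over $\Q$ and an imaginary quadratic field, (\ref{e:minimal}) is the conjecture of Mazur and Bertolini--Darmon (\cite[Conjecture 3.8]{bd1}; see also \cite{bd2,ho}). It says that the anticyclotomic height and the second derived height have the largest ranks allowed by their symmetries. The last assertion of (3) is the sign conjecture of \cite{mr1}. In that setting the $\Lambda$-rank is known, under standard hypotheses, from the work of Cornut and Vatsal (\cite{co,va}). The rest is open in general; see \cite{ch} for the case of rank two. Our method gives nothing over number fields.

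Over function fields, Breuer proved the non-triviality of higher Heegner points (\cite{bre}), and Papanikolas gave conditions for the non-degeneracy of the height attached to the Carlitz tower (\cite{pa}). We know of no earlier result on the non-degeneracy of derived heights in characteristic $p$.

We need no Heegner hypothesis and no condition at the bad places. The ranks can be arbitrarily large (\cite{ul}). The numbers $r^{\pm}$ are Selmer ranks, and they equal the Mordell--Weil ranks when the $p$-part of the Tate--Shafarevich group is finite. By the control theorem of \cite{ta}, (\ref{e:type}) implies that $\Sel_{p^\infty}(E/K_n)$ has corank $\varepsilon p^n+O(1)$. Whenever $\varepsilon=0$ and the main conjecture holds for $L_\infty$ (see \cite{ttt}), part (1) also gives the order of vanishing of the $p$-adic $L$-function.

Part (2) shows that the restriction to general extensions is necessary. The formula (\ref{e:minimal}) fails for some $K_\infty$ as soon as $r\ge2$. The sign conjecture fails for some $K_\infty$ as soon as $r$ is odd and $r^+r^-\ne0$. We do not decide whether a special $K_\infty$ can have $\Lambda$-rank larger than $\varepsilon$.

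The paper is arranged as follows. Section \ref{s:end} deduces the Main Theorem from Lemma \ref{l:key}, which says that any finite part of the Taylor expansion of a skew-symmetric matrix presenting $X(K_\infty)_I$ can be prescribed. That lemma is proved in Section \ref{s:height}, by showing that the heights of twisted Selmer classes satisfy no unexpected linear relation. Section \ref{s:selmer} supplies the description of Selmer classes which this requires.

\section{The Serre--Tate parameter and the Selmer groups}\label{s:selmer}

In this section we represent Selmer classes by elements of the multiplicative group, and we compute the Tate pairing in these terms. We then define Selmer groups with unipotent coefficients and compare them with $X(L_\infty)$.

The Main Theorem is invariant under isogeny. If $j(E)\in k^p$, then $E$ is the Frobenius twist of another curve over $k$. So we may assume that $j(E)\notin k^p$, and we do so from now on.

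Let $F$ be a separable closure of $K$ and put $G=\Gal(F/K)$. For each place $v$ we embed $F$ in a separable closure $F_v$ of $K_v$, and write $G_v\subset G$ for the decomposition group. For an abelian group $M$ put $\widehat M=\varprojlim M/p^n$. The groups $F^\times/p^n$, and others like them, are written additively. Cohomology of group schemes is flat cohomology.

\subsection{Anticyclotomic characters}

The following is the local Leopoldt property (\cite{ki}, \cite[\S2.5]{klt}). For a finite non-empty set $\Sigma$ of places of $K$, let $\cO_\Sigma$ be the ring of $\Sigma$-integers.

\begin{lemma}\label{l:leo}
For every place $v$ the map $F^\times/p^n\to F_v^\times/p^n$ is injective. The map $\cO_\Sigma^\times\otimes\Z_p\to\widehat{K_v^\times}$ is injective, and its cokernel is torsion free.
\end{lemma}

\begin{proof}
The extensions $F_v/F$ and $K_v/K$ are separable, so they contain no new $p$-th roots. This gives the first assertion. It also shows that the second map is injective modulo $p$. Its source is free of finite rank and its target is torsion free, and the rest follows.
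\end{proof}

Let $\HH$ be the Galois group of the maximal abelian pro-$p$ extension of $K$ unramified outside $S$. Put $\fX=\Hom_{\mathrm{cont}}(\HH,\Q_p)$, and let $\fX^{\pm}$ be the eigenspaces of $\tau$. Anticyclotomic $\Z_p^d$-extensions correspond to $d$-dimensional subspaces of $\fX^-$.

\begin{lemma}\label{l:anti}
The space $\fX^-$ has infinite dimension. In an anticyclotomic $\Z_p^d$-extension the places above $S$ have finite residue fields.
\end{lemma}

\begin{proof}
By class field theory, $\HH$ is an extension of the $p$-completed divisor class group by the group of principal local units at $S$. So its torsion is finite, and its quotient by the torsion is a product of copies of $\Z_p$. Choose $f_1,f_2,\dots\in K^\times$, congruent to $1$ at $S$, such that the elements $f_i/\tau f_i$ are multiplicatively independent. By Lemma \ref{l:leo} the local units which they define are independent over $\Z_p$ in $\HH$, and $\tau$ inverts them. Hence $\dim\fX^-=\infty$.

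If $\lambda\in\fX^-$ is unramified at one place of $S$, then it is unramified everywhere. It is then a multiple of the degree character, so it lies in $\fX^+$ and is zero. Thus the inertia groups at $S$ are open in the Galois group of any anticyclotomic $\Z_p^d$-extension.
\end{proof}

\subsection{The Serre--Tate parameter}

Let $L$ be a separable algebraic extension of $K$ or of some $K_v$. Write $L^s$ for its separable closure and $G_L$ for $\Gal(L^s/L)$. A curve with a point of order $p$ over $L^s$ is the Frobenius twist of its quotient by that point. Since $j(E)$ is not a $p$-th power in $L^s$, we have
\begin{equation}\label{e:notors}
E(L^s)[p]=0.
\end{equation}
So over $L^s$ the group scheme $E[p^n]$ has cohomology only in degree one, and the same holds for $\mu_{p^n}$. This gives
\begin{equation}\label{e:flat}
H^{i+1}(L,E[p^n])=H^i(G_L,E(L^s)/p^n),\qquad \Br(L)[p^n]=H^1(G_L,L^{s\times}/p^n).
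\end{equation}

The curve $E$ is ordinary over $k$. The \'etale quotient of $E[p^n]$ is $\Z/p^n(\kappa)$ for a character $\kappa:\Gal(F/k)\to\Z_p^\times$, and the Weil pairing identifies the connected part with $\mu_{p^n}(\kappa^{-1})$. The cohomology of the connected--\'etale sequence over $L^s$ gives Voloch's exact sequence (\cite{vo})
\begin{equation}\label{e:voloch}
0\longrightarrow\Z/p^n(\kappa)\stackrel{q}{\longrightarrow}(L^{s\times}/p^n)(\kappa^{-1})\longrightarrow E(L^s)/p^n\longrightarrow0.
\end{equation}
Here $q\in\widehat{F^\times}$ is the Serre--Tate parameter, and $gq=\kappa(g)^2q$. By (\ref{e:voloch}) and Lemma \ref{l:leo},
\begin{equation}\label{e:inj}
E(F)/p^n\longrightarrow E(F_v)/p^n\quad\text{is injective for every }v.
\end{equation}

Suppose that $L/K_v$ is finite and that $E$ has good ordinary reduction at $v$. Then $\kappa$ is unramified at $v$. Its value at Frobenius is the unit root of the reduction, which is not a root of unity. Let $\cO$ be the valuation ring of the maximal unramified extension $L^{\ur}$. The connected--\'etale sequence over $\cO$ shows that
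\begin{equation}\label{e:units}
\cO^\times/p^n\text{ is the inverse image of }E(L^{\ur})/p^n\text{ in (\ref{e:voloch})}.
\end{equation}

For a finite Galois module $W$ killed by $p^n$, put
$$H(L,W)=(E(L^s)\otimes W)^{G_L}.$$
By (\ref{e:notors}), the sequence (\ref{e:voloch}) stays exact after tensoring with $W$. So each $x\in H(L,W)$ has a \emph{representative} $(u,c)$. This means that $u\in L^{s\times}\otimes W(\kappa^{-1})$ lifts $x$ and that $c$ is the $1$-cocycle with values in $W(\kappa)$ for which $du=qc$. The other representatives are the pairs $(u+qa,c+da)$ with $a\in W$. We write
$$\delta x=[c]\in H^1(L,W(\kappa)).$$

Let $W$ and $W'$ be free over $\Z/p^n$, and suppose that they carry an invariant pairing $w\cdot w'\in\Z/p^n$. Let $x\in H(L,W)$ and $y\in H(L,W')$ have representatives $(u,c)$ and $(u',c')$. Then $\xi=c\cup u'+u\cup c'$ is a $1$-cocycle with values in $L^{s\times}/p^n$. Explicitly,
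\begin{equation}\label{e:xi}
\xi(g)=c(g)\cdot u'+u\cdot c'(g)+\bigl(c(g)\cdot c'(g)\bigr)\,q .
\end{equation}

\begin{lemma}\label{l:cup}
Up to a universal sign, the class of $\xi$ in $\Br(L)$ is the cup product of $x$ and $y$ under the Weil pairing.
\end{lemma}

\begin{proof}
We may take $W'$ to be the dual of $W$. Put $Z=E[p^n]\otimes W$, so that $y$ is a class for the Cartier dual of $Z$. It defines an extension $0\to\mu_{p^n}\to Y\to Z\to0$ killed by $p^n$, and cup product with $y$ is the connecting map, up to sign. As in (\ref{e:flat}), we can compute this map from the sequence of Galois modules
$$0\longrightarrow L^{s\times}/p^n\longrightarrow H^1(L^s,Y)\longrightarrow E(L^s)\otimes W\longrightarrow0.$$

Over $L^s$ the class $y$ comes from the class $u'$ for the dual of the \'etale quotient of $Z$. Normalize the sign of $Y$ so that over $L^s$ it is pulled back from the extension of that quotient by $\mu_{p^n}$ with Kummer class $u'$. This splits the connected part $Y^0$ over $L^s$, and it presents $H^1(L^s,Y)$ as the cokernel of the equivariant map
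$$W(\kappa)\longrightarrow L^{s\times}\otimes\bigl(\Z/p^n\oplus W(\kappa^{-1})\bigr),\qquad a\longmapsto(a\cdot u',\,qa).$$
The action on $\Hom(\mu_{p^n},Y^0)=\Z/p^n\oplus W(\kappa^{-1})$ has the form $g(z,b)=(z+\phi_g(gb),gb)$. Since $du'=qc'$ and $q$ has exact order $p^n$, equivariance forces $\phi_g(b)=-b\cdot c'(g)$. Now $(0,u)$ lifts $x$, and its coboundary at $g$ is
$$\bigl(-(u+qc(g))\cdot c'(g),\;qc(g)\bigr).$$
In the cokernel this equals $(-\xi(g),0)$.
\end{proof}

For $L=K_v$ we put $\langle x,y\rangle_v=\inv_v[\xi]\in\Z/p^n$. By (\ref{e:xi}) this pairing is symmetric in $x$ and $y$.

\begin{lemma}\label{l:local}
Let $v\in S$, and let $L/K_v$ be separable algebraic with finite residue field. Put $b=\kappa(\mathrm{Fr}_L)-1\ne0$.
\begin{enumerate}
\item Let $x\in H(L,\Z/p^n)$. If $x\in E(L)/p^n$, then $b\,\delta x=0$. If $\delta x=0$, then $bx\in E(L)/p^n$.
\item The continuous cohomology group $H^1(G_v,\widehat{F_v^\times}(\kappa^{-1}))$ is finite.
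\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $L/K_v$ is finite. In a finite unramified extension of $L$, the group of units and the group of points of $E$ are cohomologically trivial, and they have no $p$-torsion. So their tensor products with finite $p$-primary modules are cohomologically trivial (\cite[Chap.~IX]{se}).

If $x\in E(L)/p^n$, then $\delta x$ is unramified by (\ref{e:units}), and so it is killed by $b$. If $\delta x=0$, then $x$ has an invariant lift $u\in(L^{\ur\times}/p^n)(\kappa^{-1})$. The valuation of $u$ is killed by $b$. By (\ref{e:units}), $bx$ is then an invariant element of $E(L^{\ur})/p^n$, and so it lies in $E(L)/p^n$.

Since $\Br(K_v^{\ur})=0$, the valuation identifies $H^1(G_v,(F_v^\times/p^n)(\kappa^{-1}))$ with the unramified $H^1$ of $\Z/p^n(\kappa^{-1})$. These groups have bounded order. It follows that the groups $H^0$ satisfy the Mittag-Leffler condition, and we obtain (2).
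\end{proof}

The next lemma is the second place where we use that $j(E)$ is not constant. Related results on purely inseparable points are in \cite{gh,am}.

\begin{lemma}\label{l:delta}
The map $\delta:\cS\to H^1(K,\Q_p(\kappa))$ is injective.
\end{lemma}

\begin{proof}
There is a place $w$ at which $j(E)$ takes a supersingular value. Let $L/K_w$ be a finite separable extension over which $E$ has good reduction. Let $x\in\varprojlim\Sel_{p^n}(E/K)$ satisfy $\delta x=0$. The reduction has no point of order $p$, so the image of $x$ in $\widehat{E(L)}$ is a point $Q$ of the formal group.

The \'etale quotient of $E[p^n]$ is the kernel of the iterated Verschiebung $V^n:E^{(p^n)}\to E$, and on points $\delta$ is the connecting map of this isogeny. Hence $Q=V^nQ_n$ with $Q_n\in E^{(p^n)}(L)$. The reduction of each Verschiebung is purely inseparable. Therefore $Q_n$ lies in the formal group, and each of the $n$ steps increases the valuation of the formal parameter. As $n$ is arbitrary, $Q=0$. Then $x=0$ by (\ref{e:inj}).
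\end{proof}

\subsection{The duality theorems}

We use the local duality of Tate and Shatz (\cite[III.6.10, III.7.8]{mi}) and the Cassels--Poitou--Tate sequence in the form given by \v Cesnavi\v cius (\cite[Theorems 3.2 and 4.2]{ce}, in the limit over the open sets).

\begin{theorem}\label{t:dual}
The groups $H^i(K_v,E[p^n])$ and $H^{2-i}(K_v,E[p^n])$ are Pontryagin dual, and $E(K_v)/p^n$ is its own annihilator. Let $\cC_v\subset H^1(K_v,E[p^n])$ be compact open subgroups, equal to $E(K_v)/p^n$ for almost all $v$. Then the group $\Sel^{\perp}$ of global classes orthogonal to every $\cC_v$ is finite, and there is an exact sequence
\begin{multline*}
H^1(K,E[p^n])\longrightarrow\bigoplus_vH^1(K_v,E[p^n])/\cC_v\longrightarrow(\Sel^{\perp})^{\vee}\\
\longrightarrow H^2(K,E[p^n])\longrightarrow\bigoplus_vH^2(K_v,E[p^n]).
\end{multline*}
\end{theorem}

\begin{corollary}\label{c:dual}
We have $H^2(K_v,E[p^n])=0$ and $H^2(K,E[p^n])=0$. The map $H^1(K,E[p^n])\to\bigoplus_{v\notin S}H^1(K_v,E[p^n])/\cC_v$ is surjective.
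\end{corollary}

\begin{proof}
The local vanishing is dual to (\ref{e:notors}). By (\ref{e:inj}), the group $H^1(K_v,E[p^n])$ for a single $v\in S$ already maps onto $(\Sel^{\perp})^\vee$. This gives the other two assertions.
\end{proof}

\subsection{Selmer groups with unipotent coefficients}

Let $W$ run through the finite $p$-primary $\HH$-modules. All their composition factors are $\Z/p$. By (\ref{e:flat}) and Corollary \ref{c:dual}, the functors $H(K,W)$ and $H(K_v,W)$ are exact.

For $v\notin S$ and $L/K_v$ unramified, let $E^\circ(L)$ be the group of points which reduce into the identity component of the N\'eron model. Put
$$H_\circ(K_v,W)=(E^\circ(K_v^{\ur})\otimes W)^{G_v}.$$
Let $n_E$ be the product of the orders of all the geometric component groups of $E/K$. The map $H_\circ(K_v,W)\to H(K_v,W)$ is injective at good places, and its kernel is always killed by $n_E$.

Let $L/K_v$ be finite and unramified, with $G_L$ acting trivially on $W$. By Lang's theorem $E^\circ(L)$ is cohomologically trivial, and by (\ref{e:notors}) so is $E^\circ(L)\otimes W$. Hence $H_\circ(K_v,W)$ is exact in $W$, and it consists of traces from $E^\circ(L)\otimes W$. By the projection formula and the isotropy of the points over $L$, we get
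\begin{equation}\label{e:orth}
\langle H_\circ(K_v,W),H_\circ(K_v,W')\rangle_v=0.
\end{equation}

Let $\cG(W)$ be the group of families $(x,(x_v)_{v\notin S})$ in which $x\in H(K,W)$ and $x_v\in H_\circ(K_v,W)$ have the same image in $H(K_v,W)$. It is the kernel of the map
$$H(K,W)\oplus\bigoplus_{v\text{ bad}}H_\circ(K_v,W)\longrightarrow\bigoplus_{v\text{ bad}}H(K_v,W)\oplus\bigoplus_{\substack{v\text{ good}\\ v\notin S}}\frac{H(K_v,W)}{H_\circ(K_v,W)}.$$
Both sides are exact in $W$. The map is onto for $W=\Z/p$ by Corollary \ref{c:dual}, and hence for all $W$. Therefore $\cG$ is exact.

By a \emph{unipotent representation} we mean a finite-dimensional continuous $\Q_p$-representation $W$ of $\HH$ with trivial composition factors. For a stable lattice $W_0$ we put
$$\cG(W_0)=\varprojlim\cG(W_0/p^n),\qquad\cG(W)=\Q_p\otimes\cG(W_0),$$
and we treat $H$ and $H_\circ$ in the same way. The transition maps are onto, so these functors are again exact. Representatives, the map $\delta$ and the pairings pass to the limit. Put
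$$\cL(W)=\bigoplus_{v\in S}H(K_v,W),\qquad\cL_0(W)=\{x\in\cL(W)\mid\delta x=0\},$$
and give $\cL$ the pairing $\langle\ ,\ \rangle=\sum_{v\in S}\langle\ ,\ \rangle_v$. By (\ref{e:inj}) we can regard $\cG(W)$ as a subspace of $\cL(W)$. We define
$$\Sel(W)=\cG(W)\cap\cL_0(W).$$

\begin{lemma}\label{l:lagr}
\begin{enumerate}
\item The functors $\cG$, $\cL$ and $\cL_0$ are exact on unipotent representations.
\item For any invariant pairing $W\times W'\to\Q_p$ we have
$$\langle\cG(W),\cG(W')\rangle=0=\langle\cL_0(W),\cL_0(W')\rangle.$$
\item We have $\Sel(\Q_p)=\cS$, and the pairing identifies the dual of $\cS$ with $\cL(\Q_p)/(\cG(\Q_p)+\cL_0(\Q_p))$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $v\in S$ we have $H^0(G_v,W(\kappa))=0$. So $\cL_0(W)$ is the sum of the spaces $H^0(G_v,\widehat{F_v^\times}\otimes W(\kappa^{-1}))$. These are exact in $W$ by Lemma \ref{l:local}(2), and this proves (1).

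The first equality in (2) follows from (\ref{e:orth}) and the reciprocity law for $\Br(K)$. The second follows from (\ref{e:xi}), with $c=c'=0$.

Let $\Sel_n^S$ be the $p^n$-Selmer group with no condition at $S$. By Theorem \ref{t:dual} and (\ref{e:inj}), there is an exact sequence
\begin{multline*}
0\longrightarrow\Sel_{p^n}(E/K)\longrightarrow\Sel^S_n\oplus\bigoplus_{v\in S}E(K_v)/p^n\\
\longrightarrow\bigoplus_{v\in S}H(K_v,\Z/p^n)\longrightarrow\Sel_{p^n}(E/K)^\vee\longrightarrow0.
\end{multline*}
It stays exact in the projective limit. Indeed, the first term is finite, the transition maps of the third term are onto, and the last term has as its limit the finitely generated module $\Sel_{p^\infty}(E/K)^\vee$. The kernel and the cokernel of $\cG(\Z/p^n)\to\Sel_n^S$ are killed by $n_E$. Together with Lemma \ref{l:local}(1), this shows that the second term becomes $\cG(\Q_p)\oplus\cL_0(\Q_p)$ after tensoring with $\Q_p$. This proves (3).
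\end{proof}

\begin{lemma}\label{l:control}
Let $L_\infty/K$ be an anticyclotomic $\Z_p^d$-extension with group $\Gamma$. For unipotent representations $W$ of $\Gamma$ there is a functorial isomorphism $\Hom_\Lambda(X(L_\infty),W)=\Sel(W)$.
\end{lemma}

\begin{proof}
Put $W_n=W_0/p^n$ and $L_v=L_\infty K_v$. By (\ref{e:notors}),
$$\Hom_\Lambda(X(L_\infty),W_n)=(\Sel_{p^n}(E/L_\infty)\otimes W_n)^\Gamma.$$
This is the group of $x\in H(K,W_n)$ which lie in $E(L_v)\otimes W_n$ for every $v$. It suffices to compare these local conditions with those defining $\Sel(W)$, up to factors independent of $n$ and $v$.

Let $v\notin S$. The image of $H_\circ(K_v,W_n)$ lies in $E(L_v)\otimes W_n$, by its description in terms of traces. Conversely, multiplication by $n_E$ sends $E(L_v)$ into $E^\circ(L_v)$.

Let $v\in S$. By Lemma \ref{l:anti} we can apply Lemma \ref{l:local}(1) to $L_v$. If $\delta x=0$ on $G_v$, then $bx\in E(L_v)\otimes W_n$. If $x\in E(L_v)\otimes W_n$, then $b\,\delta x$ vanishes over $L_v$. Since $b$ kills $H^0(L_v,W_n(\kappa))$, inflation and restriction give $b^2\delta x=0$ on $G_v$.
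\end{proof}

\section{The height pairings}\label{s:height}

We now attach a height pairing to each $\mu\in\fX$ and study the linear relations among its values. We then present $X(L_\infty)$ near the trivial character by a skew-symmetric matrix whose derivatives are heights. The definition of a height as a Bockstein map is standard (\cite[Chap.~11]{ne}, \cite{ho}). The matrix is a local form of the organizing matrix of Mazur and Rubin (\cite{mr2}).

\subsection{Relations among heights}

Let $W$ and $W'$ be unipotent representations with an invariant pairing into $\Q_p$. For $\mu\in\fX$, let $W_\mu=W\oplus\eta W$, where $\eta^2=0$ and $g$ acts as $(1+\mu(g)\eta)g$.

Let $x\in\Sel(W)$ and $y\in\Sel(W')$. By Lemma \ref{l:lagr}(1), $x$ has lifts $\tilde x\in\cG(W_\mu)$ and $\tilde x_0\in\cL_0(W_\mu)$, and $\tilde x-\tilde x_0=\eta z$ with $z\in\cL(W)$. We define
$$B_\mu(x,y)=\langle z,y\rangle.$$
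By Lemma \ref{l:lagr}(2) this does not depend on the lifts. It is functorial, and it is linear in the pairing $W\times W'\to\Q_p$. It is also linear in $\mu$, because the class of the extension $W_\mu$ is linear in $\mu$.

Let $G_0$ be the intersection of the kernels of $\kappa$ and of $G\to\HH$. If $(u,c)$ represents $x$, then the restriction of $c$ to $G_0$ is a homomorphism $c_x:G_0\to W$ which depends only on $x$.

\begin{lemma}\label{l:relation}
If $B_\mu(x,y)=0$ for all $\mu\in\fX$, then $c_x(g)\cdot c_y(g)=0$ for all $g\in G_0$.
\end{lemma}

\begin{proof}
Fix $v_0\in S$. Choose representatives $(u,c)$ of $x$ and $(u',c')$ of $y$ such that $c$ and $c'$ vanish on $G_{v_0}$. After scaling, we may assume that the classes, their representatives and the pairing are integral for some stable lattices $W_0$ and $W_0'$.

All local invariants of the cocycle $\xi$ of (\ref{e:xi}) vanish. Outside $S$ this is (\ref{e:orth}), and at $S$ it holds because $\delta x$ and $\delta y$ vanish there. So $\xi$ is a coboundary modulo each $p^n$. The transition maps between the groups $(F^\times/p^n)^G=K^\times/p^n$ are onto, and therefore
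$$\xi=d\theta\quad\text{with}\quad\theta\in\widehat{F^\times}.$$
Since $\xi$ vanishes on $G_{v_0}$, the image of $\theta$ in $\widehat{F_{v_0}^\times}$ lies in $\widehat{K_{v_0}^\times}$. We shall show that $\theta$ is fixed by $G$.

Fix $n$. Choose a finite set $\Sigma\supset S$ such that $\cO_\Sigma$ has class number one. Take it so large that at each $v\notin\Sigma$ the reduction of $E$ is good ordinary and $\theta$ is represented modulo $p^n$ by a unit of $K_v^{\ur}$. Put
$$\Delta=\widehat{K_{v_0}^\times}/(\cO_\Sigma^\times\otimes\Z_p).$$
By class field theory, this is the Galois group of the maximal abelian pro-$p$ extension of $K$ which is unramified outside $v_0$ and split at $\Sigma\setminus\{v_0\}$. By Lemma \ref{l:leo} it is torsion free, so it is a product of copies of $\Z_p$.

Let $\mu:\Delta\to\Z_p$ be a continuous homomorphism. Lift $x$ to $\tilde x\in\cG(W_0\oplus\eta W_0)$, and take a representative of $\tilde x$ of the form $(u+\eta u_1,c+\eta c_1)$. Then
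$$dc_1=-\mu\cup c,\qquad du_1=qc_1-\mu\cup u.$$
It follows that $d(c_1\cup u'+u_1\cup c')=-\mu\cup\xi=d(\mu\cup\theta)$. Hence
$$\omega=c_1\cup u'+u_1\cup c'-\mu\cup\theta$$
is a $1$-cocycle with values in $\widehat{F^\times}$. We compute its local invariants.

(a) Let $v\notin\Sigma$. By (\ref{e:units}), the coordinates of $q$, $u$, $u_1$ and $u'$ are units of $K_v^{\ur}$ modulo $p^n$. So modulo $p^n$ the cocycle $\omega$ is unramified and has unit values. Thus $\inv_v\omega\equiv0\pmod{p^n}$.

(b) Let $v\in\Sigma\setminus\{v_0\}$. Then $\mu$ vanishes on $G_v$. So locally $\tilde x=x+\eta x_1$, where $x_1$ is represented by $(u_1,c_1)$, and $\inv_v\omega=\langle x_1,y\rangle_v$. If $v\notin S$, this is zero by (\ref{e:orth}). If $v\in S$, we take $x$ as the component of $\tilde x_0$ at $v$, and then $\inv_v\omega=\langle z,y\rangle_v$.

(c) On $G_{v_0}$ we have $c=c'=0$. So there $c_1$ is a cocycle, $u'$ is invariant, and $\omega=c_1\cup u'-\mu\cup\theta$. We have $\eta\,\delta z=\delta\tilde x=\eta[c_1]$. Since $H^0(G_{v_0},W(\kappa))=0$, this gives $\delta z=[c_1]$. By (\ref{e:xi}) and local class field theory,
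$$\inv_{v_0}\omega=\langle z,y\rangle_{v_0}\pm\mu(\theta).$$

The reciprocity law now gives
$$\mu(\theta)\equiv\pm B_\mu(x,y)=0\pmod{p^n}.$$
As $\mu$ is arbitrary, the image of $\theta$ lies in $p^n\Delta$. So $\theta$ agrees with an element of $K^\times$ in $F_{v_0}^\times/p^n$, and by Lemma \ref{l:leo} it does so in $F^\times/p^n$. Since $n$ is arbitrary, $\theta$ is fixed by $G$, and $\xi=0$.

For $g\in G_0$, the formula (\ref{e:xi}) gives
$$0=\xi(g^2)-2\xi(g)=2\bigl(c_x(g)\cdot c_y(g)\bigr)q.$$
The element $q$ is not torsion, and the lemma follows.
\end{proof}

\subsection{The skew-symmetric matrix}\label{subs:matrix}

Fix a basis $\bar x_1,\dots,\bar x_r$ of $\cS$ with $\tau\bar x_i=e_i\bar x_i$ and $e_i=\pm1$.

Let $L_\infty/K$ be an anticyclotomic $\Z_p^d$-extension, and let $\lambda_1,\dots,\lambda_d$ be a basis of $\Hom(\Gamma,\Q_p)$. Put $R=\Q_p[[t_1,\dots,t_d]]$, with maximal ideal $\fm$. The character
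$$\Psi(g)=\exp(\lambda_1(g)t_1+\dots+\lambda_d(g)t_d)$$
identifies $R$ with the completion of $\Lambda_I$. It makes every $R$-module of finite length a unipotent representation. We write $\iota$ for the involution of a power series ring which changes the sign of every variable.

\begin{definition}
An $r\times r$ matrix $(m_{ij})$ of power series without constant term is called dihedral if $m_{ji}=-m_{ij}$ and $\iota m_{ij}=e_ie_jm_{ij}$.
\end{definition}

We have $\Psi(\tau g\tau^{-1})=\iota\Psi(g)$ and $\Psi(\tau^2)=1$. So the action of $G$ on $R/\fm^n$ extends to $\Gal(F/k)$, with $\tau$ acting as $\iota$. Put $\cL(R)=\varprojlim\cL(R/\fm^n)$, and define $\cG(R)$ and $\cL_0(R)$ in the same way. These modules map onto $\cL(\Q_p)$, $\cG(\Q_p)$ and $\cL_0(\Q_p)$, and $\tau$ acts on them as an $\iota$-semilinear involution.

The $G$-invariant pairing $(a,b)\mapsto a\,\iota(b)$ on $R$ gives an $R$-valued pairing $\langle\ ,\ \rangle$ on $\cL(R)$. By the symmetry of (\ref{e:xi}) and by transport of structure,
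$$\langle y,x\rangle=\iota\langle x,y\rangle=\langle\tau x,\tau y\rangle.$$
Therefore $(x,y):=\langle x,\tau y\rangle$ is a symmetric $R$-bilinear form, and $(\tau x,\tau y)=\iota(x,y)$. Both $\cG(R)$ and $\cL_0(R)$ are isotropic for it.

\begin{lemma}\label{l:matrix}
There are a dihedral matrix $M=(m_{ij})$ over $R$ and elements $x_i\in\cG(R)$ and $z_i\in\cL(R)$ such that $x_i$ lifts $\bar x_i$ and
\begin{equation}\label{e:matrix}
\tau x_i=e_ix_i,\qquad(x_i,z_j)=\delta_{ij},\qquad x_i-\sum_jm_{ij}z_j\in\cL_0(R).
\end{equation}
For every $R$-module $W$ of finite length, the map $w\mapsto\sum x_i\otimes w_i$ identifies $\{w\in W^r\mid wM=0\}$ with $\Sel(W)$.
\end{lemma}

\begin{proof}
Lift $\bar x_i$ to $f_i\in\cL_0(R)$ with $\tau f_i=e_if_i$. By Lemma \ref{l:lagr}(3) there are $z_i\in\cL(R)$ with $(z_i,f_j)\equiv\delta_{ij}\pmod{\fm}$. After an invertible linear substitution, $(z_i,f_j)=\delta_{ij}$. Replace $z_i$ first by $\frac12(z_i+e_i\tau z_i)$, and then by $z_i-\frac12\sum_j(z_i,z_j)f_j$. We now have
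$$(z_i,f_j)=\delta_{ij},\qquad\tau z_i=e_iz_i,\qquad(z_i,z_j)=0.$$

Let $P(W)$ be the kernel of
$$\cG(W)\oplus\cL_0(W)\oplus W^r\longrightarrow\cL(W),\qquad(x,f,w)\longmapsto x-f-\sum z_j\otimes w_j.$$
By Lemma \ref{l:lagr}(3), for $W=\Q_p$ this map is onto and its kernel is $\cS$. So it is always onto, and $P$ is exact. By the five lemma, $P(R)=\varprojlim P(R/\fm^n)$ is free of rank $r$ and $P(W)=P(R)\otimes_RW$.

The map $P(R)\to R^r$ sending $(x,f,w)$ to $((x,z_j))_j$ is an isomorphism, because it is one modulo $\fm$. Let $(x_i,f_i',(m_{ij})_j)$ correspond to the $i$-th standard vector. The involution $\tau$ acts on $P(R)$, and uniqueness gives $\tau x_i=e_ix_i$ and $\iota m_{ij}=e_ie_jm_{ij}$. Also $m_{ij}\in\fm$. Since $(f_i',z_j)=\delta_{ij}$, isotropy gives
$$0=(x_i,x_j)=m_{ij}+m_{ji}.$$
Finally, $\Sel(W)$ is the part of $P(W)$ whose last component vanishes.
\end{proof}

Put $D=\Q_p[[T]]$. For $a\in\Q_p^d$ put $\lambda_a=\sum a_i\lambda_i$. If $a\ne0$, let $K_a$ be the $\Z_p$-extension cut out by $\lambda_a$. The character $\exp(\lambda_aT)$ identifies $D$ with the completed local ring of its Iwasawa algebra at the augmentation ideal.

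\begin{corollary}\label{c:matrix}
We have $X(L_\infty)\otimes R\simeq\coker M$ and $X(K_a)\otimes D\simeq\coker M(aT)$. The space $\cN(K_a)\subset\cS=\Q_p^r$ is the reduction modulo $T$ of the kernel of $M(aT)$ on $D^r$.
\end{corollary}

\begin{proof}
A finitely generated module over $R$ or $D$ is determined by its functor of homomorphisms to modules of finite length. So the two isomorphisms follow from Lemmas \ref{l:control} and \ref{l:matrix}.

For the last assertion we argue as in \cite[\S2.2]{pr}. Let $\Lambda$ and $K_n$ now refer to $K_a$. Tan's control theorem (\cite{ta}) says that, when the reduction at the ramified places is good ordinary, the map
$$\Sel_{p^\infty}(E/K_n)\longrightarrow\Sel_{p^\infty}(E/K_a)^{\Gal(K_a/K_n)}$$
has finite kernel and cokernel. Here the kernel is zero by (\ref{e:notors}). Hence
$$T_p\Sel_{p^\infty}(E/K_n)=\Hom_\Lambda(X(K_a),\Z_p[\Gal(K_n/K)]),$$
and the limit of these groups is $\Hom_\Lambda(X(K_a),\Lambda)$. Since $D$ is flat over $\Lambda$, the space $\cN(K_a)$ is the image of $\Hom_D(X(K_a)\otimes D,D)=\ker M(aT)$ in $\cS$.
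\end{proof}

\subsection{The derivatives of the matrix}

Fix $N\ge1$ and a non-zero $\lambda\in\fX^-$. Let $G$ act on $A=D/T^N$ through $\exp(\lambda T)$. Throughout this subsection we assume that $\Sel(A)$ is free of rank $r$ over $A$. If $\lambda=\lambda_a$ in the notation of Section \ref{subs:matrix}, this means that $M(aT)\equiv0\pmod{T^N}$. The images of the $x_i$ then form a basis of $\Sel(A)$, and we denote them again by $x_i$.

The pairing $(a,b)\mapsto a\,\iota(b)$ on $A$ gives $A$-valued heights $B_\mu$ on $\Sel(A)$. Put
$$h_\mu(x,y)=B_\mu(x,\tau y).$$
This form is $A$-bilinear. By transport of structure,
\begin{equation}\label{e:parity}
\iota h_\mu(x,y)=\pm h_\mu(\tau x,\tau y)\qquad\text{for }\mu\in\fX^{\pm}.
\end{equation}

\begin{lemma}\label{l:derivative}
If $\lambda=\lambda_a$ and $\mu=\lambda_b$, then
$$h_\mu(x_i,x_j)=(\partial_bm_{ij})(aT)\quad\text{in }A,$$
where $\partial_b=\sum b_l\,\partial/\partial t_l$. In particular $h_\mu$ is alternating for every $\mu\in\fX^-$.
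\end{lemma}

\begin{proof}
The substitution $t\mapsto aT+b\eta$ is a $G$-equivariant map $R\to A_\mu$. It sends $m_{il}$ to $\eta\,(\partial_bm_{il})(aT)$. By (\ref{e:matrix}), in the definition of $B_\mu(x_i,\cdot)$ we may take $z=\sum_l(\partial_bm_{il})(aT)z_l$. The formula follows from $(z_l,x_j)=\delta_{lj}$. Any $\mu\in\fX^-$ factors, together with $\lambda$, through some $L_\infty$, and this gives the last assertion.
\end{proof}

\begin{lemma}\label{l:onto}
Every alternating $A$-bilinear form $h$ on $\Sel(A)$ which satisfies $\iota h(x,y)=-h(\tau x,\tau y)$ equals $h_\mu$ for some $\mu\in\fX^-$.
\end{lemma}

\begin{proof}
Put $x=(x_1,\dots,x_r)\in\Sel(A^r)$. We first show that $c_x(G_0)$ spans $A^r$ over $\Q_p$, by the usual argument of Kummer theory (see \cite{ri}). For $\sigma\in G$ and $g\in G_0$ we have
$$c_x(\sigma g\sigma^{-1})=\kappa(\sigma)\exp(\lambda(\sigma)T)\,c_x(g).$$
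Since $\lambda\ne0$, the span is an $A$-submodule. Suppose that it is proper. By Nakayama's lemma it is proper modulo $T$, so some non-zero $\bar x\in\cS$ has $\delta\bar x$ vanishing on $G_0$. But $H^1(G/G_0,\Q_p(\kappa))=0$, because $G/G_0$ is abelian and $\kappa\ne1$. So $\delta\bar x=0$, which contradicts Lemma \ref{l:delta}.

A form $h$ as in the statement is given by its values $h(x_i,x_j)$ for $i<j$. These are arbitrary elements of the $(-e_ie_j)$-eigenspaces of $\iota$. Suppose that the lemma fails. Then there are $\Q_p$-linear forms $\ell_{ij}$ on $A$, not all zero, such that $\ell_{ij}$ kills the $(e_ie_j)$-eigenspace of $\iota$ and
\begin{equation}\label{e:rel}
\sum_{i<j}\ell_{ij}\bigl(B_\mu(x_i,x_j)\bigr)=0
\end{equation}
for all $\mu\in\fX^-$. For $\mu\in\fX^+$ each term of (\ref{e:rel}) vanishes, by (\ref{e:parity}). So (\ref{e:rel}) holds for all $\mu\in\fX$.

The left side of (\ref{e:rel}) is $B_\mu(x,x)$ for the invariant pairing
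$$w\cdot w'=\sum_{i<j}\ell_{ij}(w_i\,\iota w_j')$$
on $A^r$. By Lemma \ref{l:relation}, the quadratic form $w\mapsto w\cdot w$ vanishes on the additive group $c_x(G_0)$. This group spans $A^r$, so the quadratic form is zero. Take $w_j=1$, let $w_i$ be arbitrary, and let the other coordinates be zero. We find that $\ell_{ij}=0$ for all $i<j$, a contradiction.
\end{proof}

\subsection{Versal extensions}

In \cite[\S2.6]{klt} a $\Z_p^d$-extension is enlarged until the entries of Gross's regulator become independent. We need such an enlargement for all the coefficients of $M$ up to a given degree. The higher coefficients are not linear in the character, so we first look for a direction in which they all vanish. This is provided by Brauer's theorem.

\begin{theorem}\label{t:brauer}{\em (Brauer \cite{bra})}
Given $n$ and $N$, there is a $d_0$ such that any $n$ forms over $\Q_p$, of positive degrees at most $N$ and in at least $d_0$ variables, have a common non-trivial zero over $\Q_p$.
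\end{theorem}

\begin{lemma}\label{l:key}
For every $N\ge1$ there is an anticyclotomic $\Z_p^d$-extension $L_\infty$ whose matrix $M$ has the following property. For every dihedral matrix $M_0$ over $D$ there is a non-zero $a\in\Q_p^d$ with
$$M(aT)\equiv M_0\pmod{T^{N+1}}.$$
\end{lemma}

\begin{proof}
By Lemma \ref{l:anti} there are anticyclotomic extensions of arbitrarily large rank. Let $M'$ be the matrix of one of them. The condition $M'(aT)\equiv0\pmod{T^{N+1}}$ is a system of at most $Nr^2$ forms in $a$, of degrees between $1$ and $N$. If the rank is large enough, it has a non-zero solution by Theorem \ref{t:brauer}. We obtain a non-zero $\lambda\in\fX^-$ for which $\Sel(D/T^{N+1})$ and $\Sel(A)$ are free of rank $r$.

The forms in Lemma \ref{l:onto} make up a space of finite dimension. So we can choose $L_\infty$ such that $\Hom(\Gamma,\Q_p)$ contains $\lambda$, and such that each of these forms is $h_\mu$ for some $\mu\in\Hom(\Gamma,\Q_p)$. Let $M$ be the matrix of $L_\infty$, and write $\lambda=\lambda_{a_0}$.

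Let $\mathcal M$ be the $\Q_p$-vector space of dihedral matrices modulo $T^{N+1}$. Consider the polynomial map
$$\Phi:\Q_p^d\longrightarrow\mathcal M,\qquad\Phi(a)=M(aT).$$
By the choice of $\lambda$ we have $\Phi(a_0)=0$. By Lemma \ref{l:derivative}, the derivative of $\Phi$ at $a_0$ sends $b$ to the matrix $\bigl(T\,h_{\lambda_b}(x_i,x_j)\bigr)$. Multiplication by $T$ identifies the matrices of the forms in Lemma \ref{l:onto} with $\mathcal M$. So the derivative is surjective. By the implicit function theorem, $\Phi(\Q_p^d\setminus\{0\})$ contains a neighbourhood of $0$.

For large $n$ the matrix $M_0(p^nT)$ lies in this neighbourhood, say $M_0(p^nT)=\Phi(a')$ with $a'\ne0$. Then $a=p^{-n}a'$ has the required property.
\end{proof}

\section{Proof of the Main Theorem}\label{s:end}

We begin by putting a dihedral matrix $(m_{ij})$ over $D$ into normal form. Regard it as an alternating form on a free $D$-module with basis $y_1,\dots,y_r$. Let $\tau$ act $\iota$-semilinearly on this module by $\tau y_i=e_iy_i$. If the matrix is not zero, choose an entry $m_{ij}$ of least order in $T$. This order is odd if $e_i\ne e_j$, and even if $e_i=e_j$. For $l\ne i,j$, replace $y_l$ by
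$$y_l-\frac{m_{lj}}{m_{ij}}\,y_i+\frac{m_{li}}{m_{ij}}\,y_j.$$
The new vector is orthogonal to $y_i$ and $y_j$, and it is still an eigenvector of $\tau$ with sign $e_l$. By induction, the module is an orthogonal sum of the radical and of planes, all spanned by eigenvectors. A plane on which the form has order $m$ contributes $(D/T^m)^2$ to the cokernel. It contains one basis vector of each sign if $m$ is odd, and two of the same sign if $m$ is even.

Suppose that the radical has rank $\varepsilon$. Then there are $s$ planes. Let $m_1,\dots,m_s$ be their orders, and let $o$ of these be odd. Counting the basis vectors of each sign shows that $(m_1,\dots,m_s)$ is admissible. If $\varepsilon=1$, the same count shows that the generator of the radical has the sign for which $r^{\pm}-o$ is odd. Apply this to $M(aT)$ and use Corollary \ref{c:matrix}. We obtain the necessity of the condition in (2), and we obtain (3).

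Conversely, let $(m_1,\dots,m_s)$ be admissible. Then we can group $2s$ of the basis vectors in pairs, so that the $i$-th pair has opposite signs exactly when $m_i$ is odd. Let $M_0$ be the dihedral matrix with entries $\pm T^{m_i}$ at the $i$-th pair and zeros elsewhere. Take $N\ge1$ with $N\ge m_i$ for all $i$. Lemma \ref{l:key} gives $L_\infty$ and $a\ne0$ with $M(aT)\equiv M_0\pmod{T^{N+1}}$. Then $M(aT)$ has each $T^{m_i}$ twice among its elementary divisors. If $r$ is odd, the remaining elementary divisor is zero, because the matrix is skew-symmetric. So $K_a$ has type $(m_1,\dots,m_s)$. This proves (2). The minimal type is admissible, so it also proves the first assertion of (1).

Now let $L_\infty$ be any anticyclotomic $\Z_p^d$-extension which contains an extension of minimal type, and let $M$ be its matrix. Put $\nu=\max(r^+,r^-)-\varepsilon$. For an admissible type we have
$$\sum_{i=1}^sm_i\ \ge\ 2s-o\ \ge\ 2s-\min(r^+,r^-)=\nu,$$
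and equality holds throughout only for the minimal type. The minors of size $2s$ of $M(aT)$ generate the ideal $(T^{2\sum m_i})$ if the radical has rank $\varepsilon$, and they vanish otherwise. So for every $a$ they are divisible by $T^{2\nu}$. Hence the minors of size $2s$ of $M$ lie in $\fm^{2\nu}$.

It also follows that $K_a$ has minimal type exactly when the part of degree $2\nu$ of one of these minors is non-zero at $a$. This condition defines a Zariski open subset of $\mathbb P^{d-1}(\Q_p)$, which is non-empty by the choice of $L_\infty$. In particular $M$ has rank $2s$, so $X(L_\infty)$ has rank $\varepsilon$.

Finally let $\varepsilon=0$. Then $\det M$ lies in $\fm^{2\nu}$ and not in $\fm^{2\nu+1}$. By Corollary \ref{c:matrix}, the Fitting ideal of $X(L_\infty)_I$ becomes $(\det M)$ in the completion $R$. It is therefore principal, and so it equals the characteristic ideal of $X(L_\infty)_I$. Thus the characteristic ideal of $X(L_\infty)$ vanishes at the trivial character to order $2\nu=2\max(r^+,r^-)$, and all the assertions are proved.\qed

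\end{document}
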